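# The driven pendulum is chaotic for all parameter values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the period map of $\ddot q+a\sin q=A\sin\omega t$ has a horseshoe whenever $a,A,\omega\neq0$. More generally, let $V$ and $f$ be real trigonometric polynomials, with $f$ of mean zero. We show that $\ddot q+V'(q)=f(t)$ has infinitely many Birkhoff instability regions, each with positive topological entropy, unless $V$ is constant or $f\equiv0$. The proof uses no smallness assumption, no genericity assumption and no computer.

## 1. Introduction

The driven pendulum
$$\ddot q+a\sin q=A\sin\omega t \tag{1.1}$$
is integrable when $aA=0$ and is expected to be chaotic otherwise. Passeggi and Pirán [PP] single it out as one of the simplest physical systems whose chaos is hard to establish rigorously. The best previous results that I know are of three kinds.

* **Perturbative regimes.** Horseshoes exist for small $A$ by Melnikov's method [Me], and in rapid-forcing regimes by exponentially small splitting [DS, BFGS].
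* **Generic forcing.** Bosetto, Serra and Terracini [BST] prove chaos for an open and dense set of forcing terms. This does not decide the question for a prescribed forcing.
* **Individual parameters.** Building on [PT], Passeggi and Pirán [PP] give a finitely checkable criterion for rotational horseshoes. Capiński, Llavayol and Passeggi [CLP] verify it by computer for $(a,A,\omega)=(1.5,0.5,1)$, and for over 96.55% of the values $A\in[1,1.5]$ when $a=\omega=1$. One further parameter value is announced in [PP].

For the standard map, chaos is known for every nonzero parameter [F, O]. This rests on Ushiki's theorem [U] that a map extending to an automorphism of $\mathbb C^2$ has no saddle connection. That theorem does not apply to (1.1), whose complex solutions blow up. Indeed, the unforced pendulum does have saddle connections.

We settle the question for all parameters, and for all equations
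$$\ddot q+V'(q)=f(t) \tag{1.2}$$
with trigonometric polynomial data and mean-zero forcing. Let $\Pi$ be the period map on the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$. An *invariant circle* is a non-contractible $\Pi$-invariant simple closed curve. Rotation numbers count turns per forcing period.

**Theorem 1.** *Let $V$ be a real $2\pi$-periodic trigonometric polynomial of degree $m\ge1$. Let $f\not\equiv0$ be a real trigonometric polynomial of mean zero, and let $\Pi$ be the map over its minimal period. There is a set $\mathcal N\subset\mathbb N$ of positive lower density such that for every $N\in\mathcal N$:*

1. *$\Pi$ has no invariant circle with rotation number $N+1/m$.*
2. *$\Pi$ has a bounded Birkhoff instability region whose rotation interval contains $N+1/m$ in its interior. This region carries positive topological entropy and a rotational horseshoe.*

*These regions are pairwise disjoint. If $f$ is a pure sinusoid, $\mathcal N$ contains all large integers.*

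**Corollary 2.** *For all $a,A,\omega\ne0$, the driven pendulum (1.1) has infinitely many instability regions with rotational horseshoes, and it has a hyperbolic horseshoe. The latter persists under sufficiently small damping.*

**Corollary 3.** *For real trigonometric polynomials $V$ and $f$, with $f$ of mean zero, the following are equivalent:*

* *(a) $V$ is constant or $f\equiv0$;*
* *(b) $\Pi$ has a nonconstant real-analytic first integral;*
* *(c) $\Pi$ has zero topological entropy on every compact invariant set.*

Our regions lie at high angular velocity. The proof is by compactness, so it gives neither an explicit threshold for $N$ nor quantitative information of the kind found in [CLP]. It does not cover arbitrary continuous forcing.

**Method.** At angular velocity $v\to\infty$, we write $\Pi$ in adiabatic coordinates and continue it analytically by moving the time contour into the complex plane. The continuation reaches a strip of width of order $v\log v$. At the edge of this strip the contour passes through the complex critical points of the phase, and the force concentrates into finitely many kicks. The continued map therefore converges to a composition of shears, which is an automorphism of $\mathbb C^2$. An invariant circle would give this automorphism an invariant curve that cannot exist.

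Studying separatrices through a limit map far out in the complex domain is Lazutkin's idea (see [G]). The obstruction in §2 is a parabolic variant of Ushiki's argument.

**Results used.** Besides standard analysis, we use the following.

* **(T1) Birkhoff** (see [He, KH]). For a twist diffeomorphism of a compact annulus preserving an area form, all invariant circles are Lipschitz graphs. Suppose that a number $\rho$ between the two boundary rotation numbers is not the rotation number of any invariant circle. Then two invariant circles, with rotation numbers $\rho_-<\rho<\rho_+$, bound an instability region.
* **(T2)** Such a region carries positive entropy [An] and a rotational horseshoe for some iterate ([LT, Proposition D], as formulated in [PP, §5]).
* **(T3)** A smooth surface diffeomorphism with positive entropy on a compact invariant set has a transverse homoclinic point [K]. It then has a hyperbolic horseshoe and no nonconstant analytic first integral [Mo].
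* **(T4) Moser** [Mo]. An invariant circle of an integrable twist map with Diophantine rotation number persists under small analytic perturbations that have the intersection property.

## 2. An obstruction for automorphisms of $\mathbb C^2$

**Lemma 2.1.** *There is an absolute constant $\eta_0>0$ with the following property. Let $F$ be a holomorphic automorphism of $\mathbb C^2$, and let $u$ be holomorphic on a half-strip*
$$\Sigma=\{-3.9<\operatorname{Re}z<2\pi+3.9,\ \operatorname{Im}z>R\}.$$
*Let $T(z)$ be the first coordinate of $F(z,u(z))$. Then the following cannot both hold:*

* *(a) $|T(z)-z+ie^{iz/2}|\le\eta_0|e^{iz/2}|$ on $\Sigma$;*
* *(b) $F(z,u(z))=(Tz,u(Tz))$ whenever $z,Tz\in\Sigma$.*

*Proof.* Suppose both hold. Put $\tau(z)=-2e^{-iz/2}$. For large $\operatorname{Im}z$, (a) gives $\tau(Tz)=\tau(z)+1+O(\eta_0)$.

Consider the space of germs of smooth complex curves in $\mathbb C^2$, with the sheaf topology. It is Hausdorff by the identity theorem. Let $\mathcal X$ be its component containing the germs of the graph of $u$. This is a Riemann surface, and it is noncompact because it carries a nonconstant holomorphic function. The graph gives a holomorphic injection $\iota:\Sigma\to\mathcal X$. By (b), $F$ induces an automorphism $\hat F$ of $\mathcal X$ with $\hat F\iota=\iota T$.

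The surface $\mathcal X$ is not hyperbolic. Indeed, $\tau$ identifies part of $\Sigma\cap\{\pi<\operatorname{Re}z<3\pi\}$ with a right half-plane, in which $T$ moves points by $1+O(\eta_0)$. The hyperbolic distance in this half-plane from $T^nz$ to $T^{n+1}z$ tends to $0$. If $\mathcal X$ were hyperbolic, $\hat F$ would be an isometry, and the Schwarz–Pick lemma would force $\iota z=\iota Tz$. This is false.

Hence $\mathcal X$ is $\mathbb C$ or $\mathbb C^*$, and in a suitable coordinate $\hat F^2$ is a translation or a multiplication. In the first case put $g=\iota$. In the second, increase $R$ so that $\iota\ne0$ on $\Sigma$, and put $g=\log\iota$. Either way, $g$ is univalent on $\Sigma$, and $g(T^2z)-g(z)$ is constant on a half-strip
$$\Sigma'=\{-3.8<\operatorname{Re}z<2\pi+3.8,\ \operatorname{Im}z>R'\}.$$
The constant is nonzero by injectivity, and we scale $g$ to make it $2$.

By Koebe's distortion theorem, $2=g'(z)(T^2z-z)(1+o(1))$ as $\operatorname{Im}z\to\infty$ in $\Sigma'$. Thus $g'=(1+O(\eta_0))\tau'$ for large $\operatorname{Im}z$. Integrating along vertical lines gives $|g-\tau|\le C\eta_0|\tau|$ for large $\operatorname{Im}z$, with $C$ absolute.

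For large $R''$, the function $\tau$ takes the same value $\tau_0$ at $-\pi+iR''$ and at $3\pi+iR''$. The circles of radius $1/2$ about these points lie in $\Sigma'$, and $|\tau-\tau_0|\ge|\tau_0|/5$ on them. If $\eta_0$ is small, Rouché's theorem shows that $g$ takes the value $\tau_0$ inside both circles. This contradicts univalence. ∎

## 3. The phase in complex time

### 3.1 Normalisation

Rescaling time multiplies $V$ and $f$ by a positive constant, and shifting time conjugates $\Pi$. We may therefore assume that $f$ has minimal period $2\pi$ and that $f=P''$, where $P$ is a real trigonometric polynomial with
$$P'(t)=2b\cos dt+(\text{harmonics of order}<d),\qquad b>0.$$
Write $V(q)=\sum_{0<|j|\le m}V_je^{ijq}$, with $V_m\ne0$.

Throughout, $v$ is large, constants do not depend on $v$, and $o(1)$ refers to $v\to\infty$. Put $\phi(t)=vt+P(t)$. The substitution $q=\phi(t)+x$ turns (1.2) into
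$$\ddot x=-V'(x+\phi(t)). \tag{3.1}$$
If $v=N+1/m$ and $x(t)$ solves (3.1), then so does $x(t+2\pi)+2\pi/m$. The map
$$\tilde\Pi:(x(0),\dot x(0))\mapsto(x(2\pi)+2\pi/m,\ \dot x(2\pi))$$
is a lift of $\Pi$, in which rotation numbers are reduced by $N$. It is exact symplectic, because the Hamiltonian of (3.1) is periodic in $x$.

### 3.2 Level curves

Put $y=d^{-1}\log(v/b)$ and $t=iy+s$. Uniformly for $0\le\operatorname{Im}t\le y+1$,
$$\phi(t)/v=iy+s+\tfrac id e^{-ids}+O(v^{-1/d}), \tag{3.2}$$
and this expansion may be differentiated. In particular $\phi'/v=1+e^{-ids}+o(1)$. Modulo $2\pi$, the critical points in this region are
$$t_l=iy+s_l+o(1),\qquad s_l=(2l-1)\pi/d,\quad 1\le l\le d,$$
and $\phi''(t_l)=idv(1+o(1))$. Define
$$h=\min_l\operatorname{Im}\phi(t_l)=v\big(y-\tfrac1d+o(1)\big),\qquad c_l=\sqrt{\tfrac{2\pi}{md}}\;e^{im(\phi(t_l)-ih)}.$$

**Lemma 3.1.** *There is a continuous family of $2\pi$-periodic curves $\Gamma_c\subset\{\operatorname{Im}\phi=c\}$, $|c|\le h$, with $\Gamma_0=\mathbb R$ and the following properties.*

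* *(a) They are uniformly Lipschitz graphs over $\mathbb R$. The curve $\Gamma_h-iy$ converges uniformly, and in $C^1$ away from the abscissae $s_l$.*
* *(b) Together they cut out a segment $\Lambda=[-iY,iY]$ of the imaginary axis, with $Y=y+O(1)$. On $\Lambda$ we have $\operatorname{Re}\phi'\ge v/2$.*
* *(c) For $0<|j|\le m$, the integral of $e^{ij(\phi-ic)}dt$ over any subarc of one period of $\Gamma_c$ is $O(v^{-1/2})$.*
* *(d) For fixed $\alpha\in[0,2\pi]\setminus\{s_1,\dots,s_d\}$,*
$$v^{1/2}\int_{\Gamma_h\cap\{0\le\operatorname{Re}t\le\alpha\}}e^{im(\phi-ih)}dt=\sum_{s_l<\alpha}c_l+o(1).$$

*Proof.* Fix a small $\epsilon>0$, and let $Q_l$ be the square of half-side $\epsilon$ centred at $iy+s_l$. On $Q_l$,
$$\phi'=idv(t-t_l)(1+O(\epsilon)),\qquad \phi-\phi(t_l)=\frac{(\phi')^2}{2idv}(1+O(\epsilon)).$$
So at points of $Q_l$ where $\operatorname{Im}\phi<h$, we have $|\operatorname{Re}\phi'|\ge|\phi'|/2>0$. On the top side of $Q_l$ we have $\operatorname{Re}\phi'<0$. Outside the squares, (3.2) gives $\operatorname{Re}\phi'\ge v/C$ for $0\le\operatorname{Im}t\le y$, and $\operatorname{Im}\phi>h$ for $\operatorname{Im}t=y$.

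Move up a vertical line from the real axis. The derivative of $\operatorname{Im}\phi$ along it is $\operatorname{Re}\phi'$. By the facts just listed, $\operatorname{Im}\phi$ increases strictly and reaches $h$ before the line leaves the union of the squares and the strip $0\le\operatorname{Im}t\le y$. For $0\le c\le h$, let $\Gamma_c$ consist of the points where it first equals $c$. Put $\Gamma_{-c}=\overline{\Gamma_c}$.

For $c<h$, the slope $-\operatorname{Im}\phi'/\operatorname{Re}\phi'$ of $\Gamma_c$ is uniformly bounded, and $\Gamma_h$ is the uniform limit of these curves. The convergence in (a) follows from (3.2), the implicit function theorem at abscissae other than the $s_l$, and the Lipschitz bound. Part (b) follows from (a) and (3.2).

On $\Gamma_c$ the integrand in (c) has modulus one. Moreover $|\phi''|\le Cv$ and $|\phi'|\ge (v/C)\operatorname{dist}(\operatorname{Re}t,\{\operatorname{Re}t_l\}+2\pi\mathbb Z)$. The part of the arc where this distance is below $v^{-1/2}$ contributes $O(v^{-1/2})$. One integration by parts gives the same bound for the rest. This proves (c).

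The same integration by parts shows that arcs at a fixed distance from the $s_l$ contribute $O(1/v)$. Replace the arc of $\Gamma_h$ over a short fixed interval centred at $s_l$ by the horizontal segment through $t_l$ and two vertical segments. The vertical segments rise from $\Gamma_h$, and $\operatorname{Re}\phi'\ge v/C$ on them, so they contribute $O(1/v)$. By Laplace's method, the horizontal segment contributes $v^{-1/2}c_l(1+o(1))$. This proves (d). ∎

### 3.3 The critical points do not cancel

**Lemma 3.2.** *The set $\mathcal N_0$ of those $N$ for which $|\sum_lc_l|\ge\frac12\sqrt{2\pi/(md)}$ at $v=N+1/m$ has positive lower density. If $d=1$, it contains all large $N$.*

*Proof.* Put $a_l=e^{im(\phi(t_l)-ih)}$, so that $\max_l|a_l|=1$. The case $d=1$ is clear. In general it suffices to show that $a_l\bar a_k$ has Cesàro mean zero for $l\neq k$. The bounded sequence $|\sum a_l|^2$ then has lower mean at least $1$.

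Regard $v$ as a real variable, and let $\Delta(v)=\phi(t_l)-\phi(t_k)$ and $\alpha=s_l-s_k$. The function $\phi(iy+s)/v-iy$ is a polynomial in $v^{-1/d}$ with coefficients entire in $s$. By the implicit function theorem, $\Delta/v$ is a convergent power series in $v^{-1/d}$. Also $\Delta'(v)=t_l-t_k$.

The number $\alpha$ is a multiple of $2\pi/d$, but it is not a period of $P'$. So $P'(t+\alpha)-P'(t)$ has some degree $n$ with $1\le n<d$. Hence $|\phi'(t_k+\alpha)|\asymp v^{n/d}$, and so $|t_l-t_k-\alpha|\asymp v^{n/d-1}$. It follows that
$$\Delta(v)=\alpha v+\sum_{j\le n}\gamma_jv^{j/d},\qquad\gamma_n\ne0.$$
In particular $\operatorname{Im}\Delta$ has a limit in $[-\infty,\infty]$. As this holds for all pairs, every $|a_l|$ converges.

If $|\operatorname{Im}\Delta|\to\infty$, then $a_l\bar a_k\to0$. Otherwise $\gamma_n$ is real. Then $g=m(\operatorname{Re}\Delta-\alpha v)$ satisfies $g'\to0$ monotonically and $v|g'|\to\infty$. By Fejér's theorem [KN], $g$ is equidistributed modulo $2\pi$ along each progression $v_0+d\mathbb N$. On such a progression $e^{im\alpha v}$ is constant. So $a_l\bar a_k=|a_la_k|e^{im\alpha v}e^{ig}$ has mean zero. ∎

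## 4. Analytic continuation of the period map

From now on $v=N+1/m$.

### 4.1 Adiabatic coordinates along $\Lambda$

Put $\rho=\frac2{3m}\log v$. For $(\theta,I)\in\mathbb C^2$ and $t\in\Lambda$, let
$$\ell(t)=\operatorname{Im}(\theta+It+\phi(t)).$$
For $|I|<1$, this function increases as $t$ moves up $\Lambda$.

**Lemma 4.1.** *For each $t\in\Lambda$ there is an injective holomorphic symplectic map*
$$E_t(\theta,I)=(x,\dot x)=(\theta+It,\ I)+O(v^{-1/3}),$$
*defined for $|I|<1/2$ and $|\ell(t)|<\rho-2$, and commuting with translation by $(2\pi,0)$. For fixed $(\theta,I)$, the curve $t\mapsto E_t(\theta,I)$ solves (3.1) wherever it is defined. The map $E_0$ is real.*

*Proof.* Consider series $g=\sum_jg_j(t,I)e^{ijq}$ whose coefficients are continuous on $\Lambda\times\{|I|<1\}$ and holomorphic in $I$. They form a Banach algebra with the norm $\|g\|=\sum_je^{|j|\rho}\sup|g_j|$. With $\psi(t)=\phi(t)+It$, define $(\mathcal Lg)_0=0$ and
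$$(\mathcal Lg)_j(t)=-ij\int_{\operatorname{sgn}(j)\,iY}^{t}e^{ij(\psi(s)-\psi(t))}g_j(s)\,ds\qquad(j\ne0).$$
By Lemma 3.1(b), the exponential has modulus at most $e^{-|j|v|s-t|/3}$. Hence $\|\mathcal L\|\le3/v$.

Since $\|V\|=O(v^{2/3})$, the equation $u=\mathcal L(V+u^2/2)$ has a unique solution in the unit ball, and $\|u\|=O(v^{-1/3})$. Uniqueness gives $\overline{u(\bar t,\bar q,\bar I)}=u(t,q,I)$. Set
$$\sigma=\sum_{j\ne0}\frac{u_j}{ij}e^{ijq}-\int_0^t(u^2/2)_0\,ds.$$
Then $\sigma=O(v^{-1/3})$ for $|\operatorname{Im}q|<\rho$. It is $C^1$ along $\Lambda$ and satisfies $\sigma_t+\psi'\sigma_q+\frac12\sigma_q^2+V=0$. Thus
$$S(t,x,I)=Ix-\tfrac12I^2t+\sigma(t,x+\phi(t),I)$$
solves the Hamilton–Jacobi equation of (3.1). Define $E_t$ by $\dot x=S_x$ and $\theta=S_I$, that is,
$$\dot x=I+\sigma_q,\qquad\theta+It=x+\sigma_I.$$
By Cauchy's estimates and the contraction principle, these relations can be solved in either direction. Jacobi's theorem gives the remaining assertions. ∎

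### 4.2 The continued map

Define
$$H=h+\tfrac1{2m}\log v,\qquad\kappa=e^{-H},\qquad\nu=v^{-1/(3m)},\qquad Z_\pm=\kappa\,e^{\pm i\theta-YI}.$$
Note that $\kappa\le e^{-v}$ and $Y=O(\log v)$. We work on the convex domains
$$D(r)=\{(\theta,I):\ |I|<r,\ |Z_+|<r,\ |Z_-|<r\}.$$

**Proposition 4.2.** *There is $r_0>0$ such that $\Psi=E_0^{-1}\tilde\Pi E_0$ extends holomorphically from the real annulus $|I|<r_0$ to $D(r_0)$. Write*
$$\Psi(\theta,I)=\big(\theta+\Omega(I)+\mathcal A(\theta,I),\ I+\mathcal B(\theta,I)\big),$$
*where $\mathcal A,\mathcal B$ are $2\pi$-periodic in $\theta$ and $\mathcal A$ has mean zero. Then:*

* *(i) $\Omega=2\pi/m+2\pi I+O(\nu)$, $\mathcal A=O(Y)$ and $\mathcal B=O(1)$. The mean of $\mathcal B$ is $O(\nu)$. There is $C$ such that $\Psi(D(r))\subset D(Cr)$ for each fixed $r\le r_0$ and large $v$.*
* *(ii) Each Fourier term of $\mathcal A$ or $\mathcal B$ of order $0<|j|<m$ is $O(Y\nu)$ on $D(r_0)$.*
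* *(iii) Let $v\to\infty$ along a sequence on which all the $c_l$ converge. Use the coordinate $X=\theta+iYI+iH$, for which $e^{iX}=Z_+$. Then $\Psi$ converges, locally uniformly on $\{|e^{iX}|<r_0,\ |I|<r_0\}$, to an automorphism $\Phi$ of $\mathbb C^2$. The second component of $\Phi(X,0)$ is $\beta e^{imX}+O(e^{2imX})$, where $\beta=-imV_m\lim\sum_lc_l$.*

*Proof.* **Construction.** Put $\mu(t)=v^{-1/(2m)}e^{|\ell(t)|}$. The function $\ell$ is monotone on $\Lambda$, and $\ell(\pm iY)=\operatorname{Im}\theta\pm(Y\operatorname{Re}I+h)$. Therefore
$$\min_\Lambda\mu=\max\big(|Z_+|,\ |Z_-|,\ v^{-1/(2m)}\big). \tag{4.1}$$
So for $(\theta,I)\in D(r_0)$, the points $t_0\in\Lambda$ with $\mu(t_0)<r_0$ form a nonempty segment. At these points $\rho-|\ell(t_0)|\ge\frac1{6m}\log v$, so $E_{t_0}$ is defined with room to spare.

Choose such a $t_0$. Put $c=\operatorname{Im}\phi(t_0)$ and $(x_0,p_0)=E_{t_0}(\theta,I)$. We solve (3.1) with these initial data along $\Gamma_c$, from $t_0$ to $t_0+2\pi$. Let
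$$K(t,x)=\int_{t_0}^tV'(x+\phi(s))\,ds=\sum_j ijV_j\,e^{ij(x+ic)}\int_{t_0}^te^{ij(\phi(s)-ic)}ds.$$
By Lemma 3.1(c), $K$, $K_x$ and $K_{xx}$ are $O(\mu(t_0)^m)$ for $|x-x_0|\le1$. With $p=\dot x+K$, equation (3.1) becomes
$$\dot x=p-K,\qquad\dot p=K_x\,(p-K). \tag{4.2}$$
The arc has bounded length. So if $r_0$ is small, the solution exists along the whole arc, and
$$(x,\dot x)(t_0+2\pi)=(x_0+2\pi p_0,\ p_0)+O(\mu(t_0)^m).$$
Define $(\theta',I')=E_{t_0}^{-1}\big(x(t_0+2\pi)+2\pi/m,\ \dot x(t_0+2\pi)\big)$.

This point does not depend on $t_0$. Indeed, the solution extends holomorphically to a neighbourhood of the arc, and this neighbourhood contains the arcs belonging to nearby choices of $t_0$. For $t\in\Lambda$ near $t_0$, uniqueness for (3.1) shows that the solution equals $E_t(\theta,I)$, and that the shifted solution $x(t+2\pi)+2\pi/m$ is given by $E_t(\theta',I')$. So $(\theta',I')$ is locally constant in $t_0$, hence constant.

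One choice of $t_0$ serves for a whole neighbourhood of $(\theta,I)$, so the map $(\theta,I)\mapsto(\theta',I')$ is holomorphic. For real points we may take $t_0=0$, and we recover $E_0^{-1}\tilde\Pi E_0$.

**(i)** The construction gives
$$(\theta'+I't_0,\ I')=(\theta+It_0+2\pi/m+2\pi I,\ I)+O\big(\mu(t_0)^m+v^{-1/3}\big).$$
This bounds $\mathcal A$ and $\mathcal B$. It also shows that $\mu(t_0)$ changes by a bounded factor, which with (4.1) gives the inclusion. Taking $\theta$ real and $t_0=0$ gives the estimates for the means.

**(ii)** Fix $I$, and consider a circle $|Z_+|=r$ with $r_0/2<r<r_0$. On it we may take $t_0=iY$. All terms of $K$ other than $j=m$ are then $O(v^{-1/(2m)})$.

Delete these terms, and replace $E_{t_0}$ by $(\theta+It_0,I)$. By Gronwall's inequality this changes $\Psi$ by $O(Y\nu)$. The resulting map commutes with $\theta\mapsto\theta+2\pi/m$. So the Fourier terms of order $0<j<m$ are $O(Y\nu)$ on the circle, and hence for $|Z_+|\le r$. Now let $r\to r_0$. The terms with $j<0$ follow because $\Psi$ is real.

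**(iii)** On compact sets of $(X,I)$ we may again take $t_0=iY$. Put $\hat x=x+iH$. Then $E_{t_0}$ tends to the identity as a map $(X,I)\mapsto(\hat x,\dot x)$. By Lemma 3.1(c) and (d), $K$ converges boundedly, for $\operatorname{Re}t\ne s_l$, to
$$K_\infty=imV_me^{im\hat x}\sum_{s_l<\operatorname{Re}t}\lim c_l.$$
Use $\operatorname{Re}t\in[0,2\pi]$ as the independent variable in (4.2). By Lemma 3.1(a), the right-hand sides are uniformly bounded, uniformly Lipschitz in $(\hat x,p)$, and converge for almost every value of $\operatorname{Re}t$. By Gronwall's inequality, the solutions converge to those of the limit system.

In the limit system, the velocity $p-K_\infty$ is constant between consecutive points $s_l$. At $s_l$ it jumps by $-imV_m(\lim c_l)e^{im\hat x}$. Hence $\Phi$ is a composition of the translation $X\mapsto X+2\pi/m$ and finitely many maps of the forms
$$(X,I)\mapsto(X+\tau I,\ I),\quad\tau\in\mathbb C,\qquad\text{and}\qquad(X,I)\mapsto\big(X,\ I-imV_m(\lim c_l)e^{imX}\big).$$
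These are automorphisms of $\mathbb C^2$. Expanding their composition gives the formula for $\beta$. ∎

## 5. Reduction to a discrete pendulum

### 5.1 Removing the harmonics below $m$

If $g=\sum g_j(I)e^{ij\theta}$ is holomorphic on $D(r)$, then
$$|g_j(I)e^{ij\theta}|\le(|Z_\pm|/r)^{|j|}\sup_{D(r)}|g|,\qquad\pm=\operatorname{sgn}j. \tag{5.1}$$
Put $\varepsilon=v\kappa$ and $U(r)=\{|\operatorname{Im}\theta|<r,\ |I|<r\}$. The symbol $\tilde O$ allows an extra fixed power of $\log v$.

**Lemma 5.1.** *There is a real, periodic, holomorphic change of variables of the form $\mathrm{id}+\tilde O(\nu)$ after which parts (i) and (iii) of Proposition 4.2 still hold with a smaller $r_0$, and*
$$\mathcal A_j(I),\ \mathcal B_j(I)=O(\varepsilon^{m+1})\qquad\text{for all }|j|<m.$$

*Proof.* The radius $r$ will be decreased finitely many times. By (5.1), $\mathcal A$ and $\mathcal B-\mathcal B_0$ are $O(\varepsilon)$ on $U(r)$.

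*The mean of $\mathcal B$.* We argue in any real periodic coordinates that are $O(\varepsilon)$-close to the present ones on $U(r)$. The invariant area form is then $dM\wedge d\theta$, with $M$ periodic in $\theta$ and $M_I=1+O(\varepsilon)$. Let $\theta'$ be the first component of $\Psi$. For real $I$, exactness gives
$$\int_0^{2\pi}\big[M(\theta',I+\mathcal B)-M(\theta',I)\big]\frac{\partial\theta'}{\partial\theta}\,d\theta=0.$$
By analyticity this also holds for small complex $I$. It says that $\int_0^{2\pi}\mathcal B\,(1+O(\varepsilon))\,d\theta=0$. Hence
$$|\mathcal B_0(I)|\le C\varepsilon\sup_{\theta\in\mathbb R}|\mathcal B(\theta,I)-\mathcal B_0(I)|. \tag{5.2}$$
For $m=1$ this already proves the lemma.

*Averaging.* Fix $\Psi_0(\theta,I)=(\theta+\Omega(I),I)$, write $\Psi=\Psi_0+R$, and let $R^{\rm lo}=\sum_{0<|j|<m}R_je^{ij\theta}$. Assume inductively that:

* on $U(r)$, $R=O(\varepsilon)$ and $R^{\rm lo}=O(\varepsilon^k)$;
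* on $D(r)$, $\Psi$ differs from the original map by $\tilde O(\nu)$.

By (5.2), this holds initially with $k=1$. Define
$$\chi=-\sum_{0<|j|<m}\big(e^{ij\Omega(I)}\,\mathrm{Id}-D\Psi_0\big)^{-1}R_j(I)\,e^{ij\theta}.$$
The inverse matrices are bounded for small $|I|$, since $D\Psi_0$ is unipotent and $e^{2\pi ij/m}\ne1$. So $\chi=O(\varepsilon^k)$ on $U(r)$, and $\chi=\tilde O(\nu)$ on $D(r)$ by Proposition 4.2(ii). Also, $\chi$ is real and solves $\chi\circ\Psi_0-D\Psi_0\,\chi=-R^{\rm lo}$.

Replace $\Psi$ by $(\mathrm{id}+\chi)\circ\Psi\circ(\mathrm{id}+\chi)^{-1}$. On a smaller $U(r)$, Taylor's formula shows that the new map is $\Psi_0+R-R^{\rm lo}+O(\varepsilon^{k+1})$.

The distance from $D(r/2)$ to the complement of $D(r)$ is at least $1/(CY)$, so Cauchy's estimates there lose only powers of $\log v$. With the inclusion in Proposition 4.2(i), this shows that the new map is defined on a smaller $D(r)$ and differs there from the old one by $\tilde O(\nu)$. The induction hypothesis therefore holds for $k+1$.

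Stop at $k=m+1$, and absorb the mean of the first component of $R$ into $\Omega$. By (5.1), we now have $\mathcal B-\mathcal B_0=O(\varepsilon^m)$ on $U(r)$. So (5.2) gives $\mathcal B_0=O(\varepsilon^{m+1})$. Changes of size $\tilde O(\nu)$ do not affect the limit $\Phi$. ∎

### 5.2 The pendulum form

From now on we use these coordinates. Fix a sequence $N\to\infty$ in $\mathcal N_0$ along which the $c_l$ converge. By Lemma 3.2, $\beta\ne0$.

Write $\beta=-i|\beta|e^{i\gamma}$ with $\gamma$ real. Let $I_0=O(\nu)$ be the real solution of $\Omega(I_0)=2\pi/m$. Set
$$\Theta=\Theta_1+i\Theta_2=m(\theta+iYI)+\gamma,\qquad J=2\pi m^2(I-I_0),$$
$$\lambda=\big(4\pi m^3|\beta|\kappa^m\big)^{1/2},\qquad w=w(\Theta)=\lambda\cosh(\Theta_2/2).$$
Let $G$ be $\Psi^m$ followed by the translation $\theta\mapsto\theta-2\pi$.

**Lemma 5.2.** *For each $\eta>0$ there is $\delta\in(0,\eta)$ such that, for large $v$, the map $G$ and a local inverse $G^{-1}$ are defined on*
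$$W=\{\Theta_2<40,\ w<2\delta,\ |J|<10w\}$$
*and satisfy*
$$G^{\pm1}(\Theta,J)=\big(\Theta\pm J+e_1^\pm,\ J\pm\lambda^2\sin\Theta+e_2^\pm\big),\qquad|e_1^\pm|\le\eta w,\quad|e_2^\pm|\le\eta w^2. \tag{5.3}$$
*Moreover, $\Psi(\Theta,J)=(\Theta+2\pi+O(w),\ J+O(w^2))$ on $W$.*

*Proof.* We work on the larger set $\{\Theta_2<50,\ w<10\delta,\ |J|<100w\}$. There
$$Z_+^m=\kappa^me^{i(\Theta-\gamma)},\qquad Z_-^m=\kappa^me^{-i(\Theta-\gamma)}e^{-2mYI}.$$
So $|Z_+|^m\asymp w^2$ and $|Z_-|\le\varepsilon$. For small $\delta$, the set lies in $D(r_0/4)$. We also have
$$Z_-^m=\kappa^me^{-i(\Theta-\gamma)}+o(w^2). \tag{5.4}$$
Indeed, if $w\le Y^{-2}$ then $YI=o(1)$, and if $w>Y^{-2}$ then both terms are $O(\varepsilon)=o(w^2)$. In particular $|Z_-|^m\le\min(Cw^2,\varepsilon)$, so $Y|Z_-|^m=o(w)$.

The increments of $\Theta$ and $J$ under $\Psi$ are $m(\Omega+\mathcal A+iY\mathcal B)$ and $2\pi m^2\mathcal B$. We have $m\Omega=2\pi+(1+o(1))J/m$. We split the Fourier series of $\mathcal A+iY\mathcal B$ and $\mathcal B$ into three parts.

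* **Terms with $|j|<m$.** Here $|e^{ij\theta}|\le Cv^mw^2/\kappa^m$. By Lemma 5.1, these terms contribute $o(w^2)$ to both functions.
* **Terms with $j\ge m$.** These form power series in $Z_+$. By Proposition 4.2(iii), both functions converge uniformly on $\{|Z_+|=r_0/2,\ |I|\le r_0/2\}$. So these terms contribute $O(w^2)$ to $\mathcal A+iY\mathcal B$, and $\big(\beta+O(|I|+|Z_+|)+o(1)\big)Z_+^m$ to $\mathcal B$.
* **Terms with $j\le-m$.** By (5.1), these contribute $O(Y|Z_-|^m)=o(w)$ to $\mathcal A+iY\mathcal B$. Since $\mathcal B$ is real, they contribute $\big(\bar\beta+O(|I|)+o(1)\big)Z_-^m$ to $\mathcal B$.

By (5.4), $\beta Z_+^m+\bar\beta Z_-^m=2|\beta|\kappa^m\sin\Theta+o(w^2)$. Therefore
$$\Psi(\Theta,J)=\big(\Theta+2\pi+J/m+\epsilon_1w,\ \ J+\lambda^2\sin\Theta/m+\epsilon_2w^2\big),$$
with $\epsilon_1,\epsilon_2=O(\delta^{1/m})+o(1)$.

Near a point $(\Theta^0,J^0)\in W$, use the variables $(\Theta,J/w(\Theta^0))$. In these variables, $\Psi-(2\pi,0)$ is $O(w)$-close to the identity on a polydisc of radius $1$. Composing $m$ times and inverting therefore create errors of only $O(w^2)$ in these variables. This gives (5.3). ∎

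## 6. The separatrices in the complex domain

In this section $\eta$ is a small absolute constant, $\delta$ is given by Lemma 5.2, and all implied constants are absolute.

**Fixed points.** Put $\hat J=J/\lambda$. On $\{|\Theta_2|<1,\ |\hat J|<5\}$, formula (5.3) and Cauchy's estimates give
$$G(\Theta,\hat J)=(\Theta,\hat J)+\lambda\big[(\hat J,\sin\Theta)+O(\eta)\big]\quad\text{in }C^1.$$
So the fixed points of $G$ in this set are points $p_k=(k\pi,0)+O(\eta)$, exactly one for each $k\in\mathbb Z$. For even $k$ the multipliers are $1\pm\lambda(1+O(\eta))$, so $p_k$ is a saddle. For odd $k$ they are $1\pm i\lambda(1+O(\eta))$, which are not real. Since $\Psi$ commutes with $G$, we have $\Psi(p_k)=p_{k+2}$.

**The unstable graph.** Put $J_0(\Theta)=2\lambda\sin(\Theta/2)$ and $\varpi=we^{\Theta_1^2}$. Define
$$\mathcal D=\{|\Theta_1|<4,\quad\varpi<\delta\text{ if }\Theta_2\le0,\quad\varpi<e^{17}\lambda\text{ if }\Theta_2\ge0\}.$$
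For large $v$, this is a bounded convex domain contained in $\{\Theta_2<36\}$. On the curved parts of its boundary, $|\Theta_2|\ge3$.

**Lemma 6.1.** *There is a holomorphic function $J^u=J_0+O(\eta^{1/3}w)$ on $\mathcal D$ whose graph has the following properties.*

* *Every point of the graph is the $G$-image of a point of the graph.*
* *If the $G$-image of a point of the graph has first coordinate in $\mathcal D$, then it lies on the graph.*
* *Near $p_0$, the graph is the local unstable manifold of $p_0$.*

*Proof.* We have $J_0J_0'=\lambda^2\sin\Theta$, and $J_0,J_0',J_0''$ are $O(w)$. So in the coordinate $\xi=J-J_0(\Theta)$, for $|\xi|\le2w$, the map $G$ becomes
$$(\Theta,\xi)\mapsto\big(\Theta+J_0+\xi+O(\eta w),\ \ (1-J_0')\xi+O(\eta w^2)\big).$$
For $\Theta\in\mathcal D$ and $|\xi|\le w/2$, Cauchy's estimates apply to the error terms. Differentiating in $\Theta$ preserves their bounds, and differentiating in $\xi$ divides the bounds by $w$.

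We have $\operatorname{Re}J_0=2w\sin(\Theta_1/2)$ and $\operatorname{Re}J_0'=w\cos(\Theta_1/2)$. The derivative of $\log\varpi$ in the direction $J_0$ is $wL$, where
$$L=4\Theta_1\sin(\Theta_1/2)+\cos(\Theta_1/2)\tanh^2(\Theta_2/2).$$
Treating separately $|\Theta_1|\in[0,1]$, $[1,\pi]$ and $[\pi,4]$, one finds
$$L+k\cos(\Theta_1/2)\ge\tfrac12\quad(k=1,2),\qquad L\ge\tfrac12\quad\text{if }|\Theta_2|\ge3. \tag{6.1}$$

Let $\mathcal F$ be the set of holomorphic functions $g$ on $\mathcal D$ with $|g|\le\eta^{2/3}\varpi$ and $|g'|\le\eta^{1/3}\varpi$. It is a compact convex subset of $C(\overline{\mathcal D})$. For $g\in\mathcal F$, let $T(\Theta)$ be the first coordinate of the image of the point $(\Theta,\xi)=(\Theta,g(\Theta))$. Then
$$T=\Theta+J_0+O(\eta^{1/3}w),\qquad T'=1+J_0'+O(\eta^{1/3}w).$$
As $\mathcal D$ is convex and $|T'-1|<1$, the map $T$ is injective.

For $\Theta\in\partial\mathcal D$, the segment from $\Theta$ to $T\Theta$ avoids $\mathcal D$. On the vertical sides this is because $|\Theta_1|$ increases along the segment. On the curved sides it is because $\varpi$ increases, by (6.1). Homotopy invariance of the degree now gives $T(\mathcal D)\supset\mathcal D$.

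So the part of the image of the graph of $g$ lying over $\mathcal D$ is the graph of a holomorphic function $\tilde g$. It satisfies
$$\tilde g\circ T=(1-J_0')g+O(\eta w^2),\qquad(\tilde g'\circ T)\,T'=(1-J_0')g'-J_0''g+O(\eta w^2).$$
Also $\varpi(T\Theta)/\varpi(\Theta)=1+wL+O(\eta^{1/3}w)$. Using (6.1) with $k=1$ and $k=2$ respectively, we obtain for small $\eta$
$$\frac{|\tilde g|}{\varpi}(T\Theta)\le\Big(1-\frac w3\Big)\eta^{2/3}+O(\eta w)\le\eta^{2/3},$$
$$\frac{|\tilde g'|}{\varpi}(T\Theta)\le\Big(1-\frac w3\Big)\eta^{1/3}+O(\eta^{2/3}w)\le\eta^{1/3}.$$
Thus $g\mapsto\tilde g$ is a continuous self-map of $\mathcal F$. By Schauder's theorem it has a fixed point $g$. Put $J^u=J_0+g$. The first two properties follow.

By Rouché's theorem, $T$ has a fixed point near $0$. The corresponding point of the graph is fixed by $G$, so it is $p_0$. Since $|T'|>1$ there, the graph is locally the unstable manifold. ∎

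**The stable graph.** The involution $(\Theta,J)\mapsto(2\pi-\bar\Theta,\bar J)$ preserves $W$ and the graph of $J_0$. It conjugates $G^{-1}$ to a holomorphic map satisfying the same estimate (5.3) as $G$. Lemma 6.1 therefore gives a holomorphic function $J^s=J_0+O(\eta^{1/3}w)$ on
$$\mathcal D^s=\{2\pi-\bar\Theta:\Theta\in\mathcal D\}.$$
Its graph has the same properties with respect to $G^{-1}$. In particular, $G$ maps this graph into itself, and near $p_2$ it is the local stable manifold of $p_2$.

## 7. Proof of Theorem 1

On $U(r_0)$, the map $\Psi$ converges uniformly to the twist map $(\theta+2\pi/m+2\pi I,\ I)$. It is exact, so it has the intersection property. By (T4), for large $v$ it has invariant graphs $\mathcal C_-$ and $\mathcal C_+$ in $\{|I|<r_0/2\}$, with fixed Diophantine rotation numbers on either side of $1/m$. Between them, $\Psi$ is an area-preserving twist map. In the original cylinder these annuli lie near $\dot q=v+P'(0)$, so they are disjoint for different $N$.

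By (T1) and (T2), part 2 of the theorem follows from part 1. We prove part 1 for all large $N\in\mathcal N_0$, which suffices by Lemma 3.2.

Suppose instead that, for infinitely many $N\in\mathcal N_0$, there is an invariant circle $\mathcal C$ with rotation number $N+1/m$. Pass to a subsequence along which the $c_l$ converge, so that §5.2 and §6 apply.

**Step 1: the circle contains a saddle connection.** The circle $\mathcal C$ carries a periodic orbit, given by a real solution of (3.1) with $x(2\pi m)=x(0)$. Its velocity $\dot x$ vanishes somewhere. For real $x$ and $t\in[0,2\pi m]$, both $K$ and $K_x$ are $O(v^{-1/2})$. So (4.2) shows that $\dot x=o(1)$ along the whole orbit.

Thus $\mathcal C$ has a point between $\mathcal C_-$ and $\mathcal C_+$. It cannot meet either of them, because the rotation numbers differ. So it lies between them, and by (T1) it is a Lipschitz graph over $\theta$. We lift it to the plane.

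The map $G$ acts on $\mathcal C$ as an increasing homeomorphism with fixed points. Between $\mathcal C_-$ and $\mathcal C_+$ we have $\mathcal A,\mathcal B=O(Y\varepsilon^m)=o(\lambda)$, by (5.1) and Lemma 5.1. So each of these fixed points has $J=o(\lambda)$. We will repeatedly use the following observation:
$$\text{at real points }(\theta,I)\text{ with }|J|\le5\lambda,\qquad\Theta_1=m\theta+\gamma\quad\text{and}\quad\Theta_2=mYI=o(1). \tag{7.1}$$
It shows that every fixed point on $\mathcal C$ is one of the $p_k$.

At such a point, the limiting directions of the right-hand branch of $\mathcal C$ form a nonempty $DG$-invariant set of rays in an open half-plane. This is impossible if the multipliers are not real, so $k$ is even. Since $\Psi(p_k)=p_{k+2}$, the fixed points on $\mathcal C$ are exactly the $p_k$ with $k$ even.

The open arc of $\mathcal C$ between $p_0$ and $p_2$ therefore consists of orbits going from one of these saddles to the other. Passing to a subsequence, we may assume that the direction is the same for all $v$. Replacing $(G,J)$ by $(G^{-1},-J)$ preserves (5.3), so we may assume that the orbits go from $p_0$ to $p_2$.

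**Step 2: the two graphs glue.** Take a point of this arc with $\Theta_1\le3.5$. Its backward orbit converges to $p_0$, so it eventually lies on the graph of $J^u$. Now follow the orbit forward. If one iterate lies on the graph and has $\Theta_2=o(1)$, then the next has $|J|\le5\lambda$. By (7.1), the next iterate again has $\Theta_2=o(1)$, so its first coordinate is in $\mathcal D$ and it lies on the graph. By induction, the given point lies on the graph of $J^u$.

In the same way, the points of the arc with $\Theta_1\ge2\pi-3.5$ lie on the graph of $J^s$. Since $2\pi-3.5<3.5$, the two functions agree along an arc. By the identity theorem they agree on the convex set $\mathcal D\cap\mathcal D^s$. So they define a single holomorphic function
$$J^*=J_0+O(\eta^{1/3}w)\quad\text{on }\mathcal D\cup\mathcal D^s.$$
This domain contains the region
$$-3.9<\Theta_1<2\pi+3.9,\qquad\Theta_2<-1,\qquad w<e^{-17}\delta. \tag{7.2}$$
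Since $G$ moves $\Theta$ by only $O(\delta)$, it maps every point of the graph over (7.2) to a point of the graph of $J^*$.

**Step 3: passage to the limit.** Put $z=\Theta-2i\log\lambda$. Then
$$z=mX+\gamma-i\log(4\pi m^3|\beta|),\qquad J=2\pi m^2I+o(1).$$
Locally uniformly in $z$, we have $J_0\to-ie^{iz/2}$ and $w\to\frac12|e^{iz/2}|$. The regions (7.2) eventually contain every compact subset of a fixed half-strip $\Sigma$ as in Lemma 2.1.

By Proposition 4.2(iii), in the coordinates $(z,J)$ the maps $G$ converge, locally uniformly on the limit of the domains $W$, to an automorphism $F$ of $\mathbb C^2$. Up to an affine conjugacy, $F$ is $\Phi^m$ followed by a translation, or the inverse of that map.

By Montel's theorem, a subsequence of the functions $J^*$ converges on $\Sigma$ to a holomorphic function $u$. The invariance in Step 2 passes to the limit and gives condition (b) of Lemma 2.1. By (5.3), the first coordinate of $F(z,u(z))$ is
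$$z-ie^{iz/2}+O\big(\eta^{1/3}|e^{iz/2}|\big),$$
with an absolute implied constant. So condition (a) also holds, provided that $\eta$ was chosen small enough. This contradicts Lemma 2.1. ∎

**Proof of the corollaries.** Corollary 2 is the case $m=d=1$, combined with (T3) and the stability of hyperbolic horseshoes under $C^1$-small perturbations.

In Corollary 3, (a) implies (b) because $\Pi$ preserves $\dot q$ when $V$ is constant and preserves the energy when $f\equiv0$. Next, (b) implies (c) by (T3). Finally, (c) implies (a) by Theorem 1. ∎
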